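# The tautological Chow ring of $\overline{\mathcal M}_{g,n}$ does not inject into cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture that the tautological rings of $\overline{\mathcal M}_{g,n}$ in Chow and in cohomology are isomorphic. Every level one eigenform of weight $k\equiv2\pmod 4$ with $L'(f,k/2)\ne0$ gives nonzero, homologically trivial tautological classes on $\overline{\mathcal M}_{2,k-4}$. For $k=18$ it follows that the recently discovered cohomological relation on $\overline{\mathcal M}_{2,14}$ fails in Chow. The proof is unconditional and uses no computer calculation.

## 1. Introduction

Let $R^*(\overline{\mathcal M}_{g,n})$ be the tautological subring of the rational Chow ring. A folklore conjecture, recorded in [CKPPPS, §1.1], says that the cycle class map
$$R^*(\overline{\mathcal M}_{g,n})\longrightarrow H^{2*}(\overline{\mathcal M}_{g,n},\mathbb Q)\tag{1}$$
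is always injective. This is known for $g=0$ [K], for $g=1$ [P1], and in finitely many further cases, including $g=2$, $n\le9$ [CL].

Canning, Kong, Pandharipande, Petersen, Pixton and Schmitt [CKPPPS] found an explicit combination of codimension 9 boundary strata of $\overline{\mathcal M}_{2,14}$,
$$\mathsf Q=[\Theta_{135}]-[\Theta_{144}]-[\Theta_{225}]+2[\Theta_{234}]-[\Theta_{333}].$$
It is supported on the divisor $\Delta_0$ of curves with a nonseparating node. They proved that $\mathsf Q$ lies outside Pixton's 3-spin relations, and also the following.

* **(Q1)** The class of $\mathsf Q$ is zero in $H^{18}(\overline{\mathcal M}_{2,14})$ and nonzero in $H_{16}(\Delta_0)$ (their Theorem 1.2 and §1.5).
* **(Q2)** If $\mathsf Q\neq0$ in Chow, then (1) is not injective whenever $g\ge2$ and $g+n\ge16$ (their Theorem 1.7).

They ask whether $\mathsf Q$ vanishes in Chow (Question 1.5), and show that nonvanishing would follow from a conjecture of Harder [H]. A footnote there reports proposed computational arguments in crystalline cohomology at the prime 19, produced by AI systems run by B. Kong and Y. Lu. The authors had not verified those arguments, and we do not use them.

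**Theorem 1.** *The class $\mathsf Q$ is nonzero in $\mathrm{CH}^9(\overline{\mathcal M}_{2,14})_{\mathbb Q}$. Hence (1) is not injective for any $g\ge2$ with $g+n\ge16$.*

This is the first case of an infinite family. Let $r_k$ be the number of normalized eigenforms $f\in S_k(\mathrm{SL}_2(\mathbb Z))$ with $L'(f,k/2)\neq0$.

**Theorem 2.** *Let $k=2a+4$ with $a\ge7$ odd. Then $r_k\geq1$, and the kernel of*
$$R^{a+2}(\overline{\mathcal M}_{2,2a})\to H^{2a+4}(\overline{\mathcal M}_{2,2a})$$
*contains at least $r_k$ copies of the irreducible $\mathfrak S_{2a}$-representation of type $(2^a)$.*

Theorem 2 does not depend on [CKPPPS]. Both theorems concern rational equivalence. We do not claim that the Abel–Jacobi invariants of these classes are nonzero.

**Method.** Arcara and Lee [AL] derive the genus two equations from two inputs. One is an invariance condition, which by [FSZ] is a condition on restrictions to the boundary. The other is a computation of Hodge numbers.

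Our argument has loose analogues of these two inputs for *arithmetic* cycles. We construct arithmetic cycles whose curvature vanishes near the boundary, and use Petersen's computation [P2] to make them homologically trivial. Pairing with them gives a reciprocity law for rational equivalences between boundary cycles (§5). A rational equivalence $\mathsf Q\sim0$ would have an Eisenstein series as its regulator, and the constant term of that series violates the law by a nonzero multiple of $L'(f,9)$ (§6). The idea that this constant term should detect a nontrivial extension is Harder's [H].

## 2. Notation and cited results

Fix an odd integer $a\geq7$ and put
$$k=2a+4,\qquad p=a+2,\qquad d=2p-1,\qquad n=2a.$$
Stacks and their Chow groups are taken over $\mathbb Q$. This loses nothing, since rational Chow groups inject under field extension. Complex points are treated as orbifolds. We put $d^c=(\partial-\bar\partial)/4\pi i$.

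### 2.1 The Kuga variety

Let $U$ be the $a$-fold fibre power of the universal abelian surface over $\mathcal A_2$. It has dimension $d$.

Let $L=\mathrm{Sym}_2(\mathbb Z)\oplus(\mathbb Z^2)^a$. Write points of $L_{\mathbb C}$ as $(\tau,z_1,\dots,z_a)=x+iy$, with $\tau=X+iY$. Let $C\subset L_{\mathbb R}$ be the cone $Y>0$. Then $U(\mathbb C)$ is the quotient of $L_{\mathbb R}+iC$ by $\mathrm{Sp}_4(\mathbb Z)\ltimes\mathbb Z^{4a}$.

Replacing $\mathrm{Sp}_4$ by its Siegel parabolic $P$ gives a covering
$$\mathrm{pr}:U_P=\Lambda\backslash(L_{\mathbb R}/L\times C)\to U(\mathbb C),\qquad \Lambda=\mathrm{GL}_2(\mathbb Z)\ltimes(\mathbb Z^2)^a,$$
where $\Lambda$ acts linearly on $L$. The map $\Phi(\tau,z)=(2\tau,2z)$ is a self-covering of $U_P$ of degree $2^d$.

Write $z_j=r_j+\tau t_j$ with $r_j,t_j\in\mathbb R^2$. The constant forms in the $dr_j,dt_j$ give the cohomology of a fibre of $U\to\mathcal A_2$. The highest weight vector $\bigwedge_j(dr_j^1\wedge dt_j^2)$ generates a representation $V$ of $\mathrm{Sp}_4$ of highest weight $(a,a)$. We regard $V$-valued $q$-forms on the base as $(q+2a)$-forms on the total space. In particular $H^3(\mathcal A_2,V)\subset H^{2p-1}(U)$.

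### 2.2 Local systems

Let $V_{l,m}$ be the irreducible symplectic local system of weight $l+m$, so that $V=V_{a,a}$. The following facts come from [P2, Theorem 2.1 and Remark 2.2] by Poincaré duality.

* **(A1)** Nontrivial $V_{l,m}$ have cohomology on $\mathcal A_2$ only in degrees $2,3,4$, and none if $l+m$ is odd. The trivial system has cohomology only in degrees $0,2$. Since $a$ is odd, $H^2(\mathcal A_2,V)=0$.
* **(A2)** In weights above $2p$, the only Hodge types of $H^3(\mathcal A_2,V)$ are $(p-1,d)$, $(d,p-1)$ and $(d,d)$.
* **(A3)** $\mathrm{gr}^W_{l+m+4}H^3(\mathcal A_2,V_{l,m})$ vanishes unless $l=m$. For $l=m$ its dimension is the number of normalized cusp eigenforms of weight $2l+4$ with vanishing central $L$-value.

We also use [P3, Theorem 2.1].

* **(A4)** The Leray spectral sequence of $\mathcal M^{ct}_{2,n}\to\mathcal A_2$ degenerates. The $q$-th direct image is $A^q\oplus B^q$, where $A^q$ and $B^q$ are sums of Tate twists of symplectic local systems, pure of weight $q$, on $\mathcal A_2$ and on the product locus $\mathrm{Sym}^2\mathcal M_{1,1}$ respectively.

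### 2.3 Toroidal compactifications

Let $\ell\ge3$ be prime and $\mathcal O=\mathbb Z[1/\ell,\zeta_\ell]$. Let $U_\ell$ be the Kuga variety of full level $\ell$ over $\mathcal O$. The analogues of $L$ and $\Lambda$ at this level are subgroups of finite index $L_\ell$ and $\Lambda_\ell$. We use the following standard facts ([FC, Chapters IV and VI.1]; see also [L1], [L2], and [Pi] for the analytic theory).

* **(T1)** $U_\ell$ has a smooth projective toroidal compactification $\mathcal X$ over $\mathcal O$, whose boundary $D$ is a relative simple normal crossing divisor. All zero-dimensional strata lie over zero-dimensional cusps.
* **(T2)** Each zero-dimensional cusp has a smooth $\Lambda_\ell$-admissible fan $\Sigma$ on the rational closure of $C$. Let $T_\Sigma$ be its toric scheme over $\mathcal O$, for the lattice $L_\ell$. The completion of $\mathcal X$ along the fibre over the cusp is the quotient by $\Lambda_\ell$ of the completion of $T_\Sigma$ along the orbits of the cones that meet $C$.
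* **(T3)** Let $W_R\subset T_\Sigma(\mathbb C)$ be the interior of the closure of $\{\min_{0\neq v\in\mathbb Z^2}v^\top Yv>R\}$, and put $\Omega_R=W_R/\Lambda_\ell$. For large $R$ and every embedding $\iota:\mathcal O\to\mathbb C$, the isomorphism in (T2) is induced by an open embedding $\Omega_R\to\mathcal X_\iota(\mathbb C)$ compatible with the uniformization of $U(\mathbb C)$.

Blowing up strata preserves these properties and makes the fans as fine as we wish [DP]. The map $\Phi$ extends to the squaring endomorphism of $T_\Sigma$ over $\mathcal O$. It induces a proper map $\Omega_R\to\Omega_{2R}$ of degree $2^d$.

### 2.4 Heights

Let $\bar L_1,\dots,\bar L_p$ be hermitian line bundles on a projective $\mathcal O$-scheme, and let $\mathcal Y$ be a cycle of absolute dimension $p$. The arithmetic intersection number $(\bar L_1\cdots\bar L_p\,|\,\mathcal Y)$ is defined in $\mathbb R/\mathbb Q\log\ell$ and has the following properties [BGS, §§2.3, 3.2].

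It is multilinear and satisfies the projection formula. On a cycle in characteristic $q$ it equals the geometric degree over $\mathbb F_q$ times $\log q$. If $\phi$ is a rational function on a horizontal integral subscheme $\mathcal Z$ of dimension $p+1$, then
$$(\bar L_1\cdots\bar L_p\,|\operatorname{div}\phi)=\int_{\mathcal Z(\mathbb C)}\log|\phi|\;c_1(\bar L_1)\cdots c_1(\bar L_p).\tag{2}$$
Here $\mathcal Z(\mathbb C)$ includes all embeddings of $\mathcal O$.

### 2.5 $K_1$-cycles

A *$K_1$-cycle* on $U$ is a rational combination $\xi=\sum m_i(Z_i,\phi_i)$ with $\sum m_i\operatorname{div}\phi_i=0$ on $U$. Here the $Z_i$ are subvarieties of dimension $p$ over $\mathbb Q$, and $\phi_i\in\mathbb Q(Z_i)^\times$. Its regulator
$$\operatorname{reg}\xi=\sum m_i\log|\phi_i|^2\,\delta_{Z_i}$$
is a real $(p-1,p-1)$-current on $U(\mathbb C)$ with $dd^c\operatorname{reg}\xi=0$.

## 3. A Hodge-theoretic lemma

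Let $\mathcal X$ be a smooth complex projective variety and $D'$ a normal crossing divisor. A smooth form on $\mathcal X\setminus D'$ is a *log form* if its coefficients in a logarithmic frame, and all their iterated derivatives along logarithmic vector fields, are bounded by powers of $|\log|q_1\cdots q_r||$. Here $q_1\cdots q_r=0$ is a local equation of $D'$.

Log forms compute $H^*(\mathcal X\setminus D')$ with its Hodge filtration [BKK, subsection "Log forms"]. By Deligne's degeneration theorem, an exact log form in $F^p$ is therefore $d$ of a log form in $F^p$.

Suppose $g$ is a log form of type $(p-1,p-1)$ and $dd^cg$ extends smoothly to $\mathcal X$. Then the pair $(dd^cg,d^cg)$ defines a class $\operatorname{res}g\in H^{2p}(\mathcal X,\mathcal X\setminus D')$.

**Lemma 3.** *Let $g$ be a real log form of type $(p-1,p-1)$.*

(a) *If $dd^cg=0$, then $[d^cg]\in F^p\cap\bar F^p$. If moreover $[d^cg]\in W_{2p-1}$, then $g$ is the $(p-1,p-1)$-component of a closed log form.*

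(b) *If $dd^cg$ extends smoothly and $\operatorname{res}g=0$, then $g=\gamma+\partial u+\bar\partial\bar u$, with $\gamma$ real and smooth on $\mathcal X$ and $u$ a log form.*

*Proof.* (a) The forms $\partial g$ and $\bar\partial g$ are closed and their sum is exact. So $[d^cg]$ is a nonzero multiple of each of their classes, and lies in $F^p\cap\bar F^p$.

Since $F^p\cap\bar F^p\cap W_{2p-1}=0$, the extra hypothesis gives $\partial g=d\psi$ for a log form $\psi\in F^p$. Then $g-\psi-\bar\psi$ is closed and has $(p-1,p-1)$-component $g$.

(b) The form $dd^cg$ is exact on $\mathcal X$. By the $\partial\bar\partial$-lemma we may subtract a smooth form from $g$ and assume $dd^cg=0$. As the residue vanishes, $[d^cg]$ comes from $\mathcal X$, so it lies in $W_{2p-1}$. By (a), $g$ is a component of a closed log form $g_1$.

Every Hodge structure of weight at least $2p-1$ is spanned by $F^p$ and $\bar F^p$. Hence $H^{2p-2}(\mathcal X\setminus D')$ is spanned by $F^p$, $\bar F^p$ and the image of $H^{p-1,p-1}(\mathcal X)$. Decompose $g_1$ accordingly, up to $d$ of a log form. Now take $(p-1,p-1)$-components and real parts. ∎

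## 4. Test forms

The space $U_P$ is a flat torus bundle over $C/\Lambda$. Forms invariant under translation in $x$ compute its cohomology, with or without compact supports. Counting factors $dx$ gives
$$H^m(U_P)=\bigoplus_jH^{m-j}\big(C/\Lambda,\textstyle\bigwedge^jL^\vee\big),\tag{3}$$
and likewise for $H^m_c$. The map $\Phi^*$ acts on the $j$-th summand by $2^j$, so the decomposition is defined over $\mathbb Q$. The function $\det Y$ identifies $C/\Lambda$ with $\mathbb R_{>0}\times B$, where $B=C/(\Lambda\times\mathbb R_{>0})$.

Let $\omega$ be a closed, compactly supported $(p-1)$-form on $B$ with values in $\bigwedge^pL^\vee_{\mathbb R}$. Assume that its compactly supported cohomology class is rational. We regard it as a closed form
$$\omega=\sum_{|J|=p}c_J\wedge dx_J$$
on $U_P$, with $\Phi^*\omega=2^p\omega$.

**Lemma 4.** *There is a real $(p-1,p-1)$-form $g$ on $U_P$, invariant under translation in $x$, such that*
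$$dd^cg=0,\qquad \Phi^*g=2^pg,\qquad d^cg=\omega+d\rho$$
*for some form $\rho$. Both $g$ and $\rho$ are supported in $\operatorname{supp}\omega$.*

*Proof.* Let $\omega_s$ be the closed form obtained from $\omega$ by replacing $dx$ with $dx+is\,dy$. The vector field $\mathcal E=\sum y_m\,\partial/\partial x_m$ is invariant under $\Lambda$ and $\Phi$. Cartan's formula gives $\frac{d}{ds}\omega_s=i\,d\iota_{\mathcal E}\omega_s$. So
$$\psi=i\int_{-1}^1\iota_{\mathcal E}\omega_s\,ds$$
is purely imaginary and satisfies $d\psi=\omega_1-\omega_{-1}$, with $\omega_1\in F^p$ and $\omega_{-1}\in\bar F^p$.

Write $\psi=\psi'+\psi_0+\psi''$, with $\psi'\in F^p$, $\psi''\in\bar F^p$ and $\psi_0$ of type $(p-1,p-1)$. Comparing types gives
$$\partial\psi_0=\omega_1-d\psi',\qquad\bar\partial\psi_0=-\omega_{-1}-d\psi''.$$
Put $g=2\pi i\psi_0$. Then $d^cg=\frac12(\omega_1+\omega_{-1})-\frac12d(\psi'-\psi'')$. Finally, $\omega_{\pm1}-\omega$ is $d$ of $i\int_0^{\pm1}\iota_{\mathcal E}\omega_s\,ds$. ∎

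Let $\chi$ be a smooth function of $\det Y$, equal to $0$ near zero and to $1$ near infinity. The *test forms* attached to $\omega$ are
$$\beta_P=dd^c(\chi g),\qquad \beta=\mathrm{pr}_*\beta_P .$$
They are closed, compactly supported and of type $(p,p)$. By Lemma 4, $[\beta_P]=[d\chi\wedge\omega]$ in $H^{2p}_c(U_P)$.

Changing $\chi$ changes them by $dd^c$ of a compactly supported form. So their pairings with $dd^c$-closed currents do not depend on $\chi$. We call $\beta$ *admissible* if $[\beta]=0$ in $H^{2p}_c(U)$.

**Lemma 5.** *Let $\theta$ be a closed $V$-valued $2$-form on the base of $U_P$, with $\Phi^*\theta=2^{p-1}\theta$ and $[\theta]\ne0$ in $H^{2p-2}(U_P)$. Then $\int\theta\wedge\beta_P\neq0$ for some admissible test form.*

*Proof.* Fibrewise multiplication by 2 splits the Leray spectral sequences of the abelian families $U$ and $U_P$ over $\mathbb Q$. Decompose the fibre cohomology further into $\mathrm{Sp}_4$-isotypic parts. Let $e$ be the resulting projector of $H^{2p-2}(U_P,\mathbb Q)$ onto the part of base degree 2 and isotype $V$. By (A1), $e\circ\mathrm{pr}^*=0$.

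The map $\Phi$ is a homomorphism of abelian families and acts on fibres by the symplectic similitude $(r,t)\mapsto(2r,t)$. So $e$ commutes with $\Phi^*$. It therefore commutes with the projector $e'$ onto the summand $j=p-1$ of (3). Both projectors fix $[\theta]$.

Choose a rational functional $\lambda_0$ with $\lambda_0[\theta]\ne0$, and put $\lambda=\lambda_0ee'$. By Poincaré duality, $\lambda$ is a rational class in the summand $j=p$ of $H^{2p}_c(U_P)$. It thus has the form $[d\chi\wedge\omega]$ with $\omega$ as above. The associated test form is admissible because $\lambda\circ\mathrm{pr}^*=0$. ∎

## 5. The reciprocity law

**Theorem 6.** *For every $K_1$-cycle $\xi$ on $U$ and every admissible test form $\beta$,*
$$\int_{U(\mathbb C)}\operatorname{reg}\xi\wedge\beta=0.$$

*Proof.* We show that the integral lies in $\mathbb Q\log\ell$ for every prime $\ell\ge3$. This suffices, because $\mathbb Q\log3\cap\mathbb Q\log5=0$.

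**Step 1: the compactification.** Choose a compact subset of $B$ containing the support of $\omega$. Take it so large that $\omega$ has a rational class in cohomology with supports in it. Let $C_0\subset C$ be its preimage.

Choose $\mathcal X$ as in §2.3, with fans so fine that the following holds at every zero-dimensional cusp. If $v$ is a ray of a cone meeting $C_0$, then the closed star of $v$ lies in $C\cup\{0\}$ and injects into the quotient by $\Lambda_\ell$.

In Steps 1–3 we fix one cusp and one embedding of $\mathcal O$. Let $D'$ be the union of the divisors $D_v$ for these rays $v$. By (T2), every component of $D$ that meets $D'$ is a smooth projective toric scheme over $\mathcal O$, and $\Phi$ acts on it by squaring.

Fix $R$ as in (T3). Choose $\chi$ so that the support of $\chi g$ has compact closure in $\Omega_{2R}$. This closure meets no component of $D$ other than those of $D'$. The coefficients of $g$ are smooth homogeneous functions of $y$. So $\chi g$, extended by zero, is a log form along $D'$.

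**Step 2: the residue is algebraic.** Consider
$$\operatorname{res}(\chi g)\in H^{2p}(\Omega_R,\Omega_R\setminus D')\cong H_{2p-2}(D').$$
Near $D'$ we have $\chi g=g$. By Lemma 4, the residue is therefore the coboundary of $[\omega]$, up to sign. Hence it is rational, and $\Phi^*$ multiplies it by $2^p$. Since $\Phi_*\Phi^*=2^d$, the map $\Phi_*$ multiplies it by $2^{p-1}$.

The intersections of components of $D'$ are disjoint unions of smooth projective toric varieties. They have no odd homology, and $\Phi_*=2^j$ on their $H_{2j}$. The Mayer–Vietoris spectral sequence shows that the $2^{p-1}$-eigenspace of $H_{2p-2}(D')$ is the image of $\bigoplus_vH_{2p-2}(D_v)$.

The cohomology ring of $D_v$ is generated by its toric divisors. So the residue is a rational combination of classes $D_{v_1}\cdots D_{v_p}$, where $D_{v_1}\subset D'$ and each $D_{v_i}$ meets $D'$.

**Step 3: two arithmetic cycles with the same curvature.** For each divisor $D_v$ just used, choose a conjugation-invariant metric on $L_v=\mathcal O_{\mathcal X}(D_v)$. We require $G_v=-\log\|1\|^2$ to be supported in a small neighbourhood of $D_v$ inside $\Omega_{2R}$. Put $\alpha_v=c_1(\bar L_v)$.

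The residue of $G_{v_1}\alpha_{v_2}\cdots\alpha_{v_p}$ is $\pm D_{v_1}\cdots D_{v_p}$. By Step 2 and Lemma 3(b),
$$\chi g=\sum_{\mathbf v}c_{\mathbf v}\,G_{v_1}\alpha_{v_2}\cdots\alpha_{v_p}+\gamma+\partial u+\bar\partial\bar u,\qquad c_{\mathbf v}\in\mathbb Q,$$
with $\gamma$ smooth and $u$ a log form along $D'$.

Multiply $u$ by a cutoff function with small support that equals 1 near $D'$, and absorb the smooth difference into $\gamma$. Then $\gamma$ has compact support in $\Omega_{2R}$. Moreover $\gamma$ and the $G_{v_1}$ vanish near every component of $D$ disjoint from $D'$. Applying $dd^c$ gives
$$\sum c_{\mathbf v}\,\alpha_{v_1}\cdots\alpha_{v_p}+dd^c\gamma=dd^c(\chi g).\tag{4}$$

Now define a second set of data, compactly supported in $\Omega_R$:
$$G'_v=\tfrac12\Phi^*G_v,\qquad\gamma'=2^{-p}\Phi^*\gamma+(\chi-\Phi^*\chi)g.$$
Since $\Phi^*D_v=2D_v$, the function $G_v'$ defines another smooth metric $\bar L'_v$ on $L_v$. The form $(\chi-\Phi^*\chi)g$ vanishes near $D$. Pull back (4) by $\Phi$ and use $\Phi^*g=2^pg$. This shows that the primed data also satisfy (4), with the same right-hand side.

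**Step 4: two height functions.** All these data live on $\Omega_R$, which does not depend on the embedding of $\mathcal O$. We use the same data at every embedding, and we sum over all zero-dimensional cusps. From now on $D'$ denotes the union over all cusps. The right-hand side of (4) becomes the pullback of $\beta$ to $U_\ell(\mathbb C)$.

For a cycle $\mathcal Y$ of absolute dimension $p$ on $\mathcal X$, put
$$h(\mathcal Y)=\sum c_{\mathbf v}(\bar L_{v_1}\cdots\bar L_{v_p}\,|\,\mathcal Y)+\frac12\int_{\mathcal Y(\mathbb C)}\gamma\ \in\ \mathbb R/\mathbb Q\log\ell .$$
Define $h'$ in the same way from the primed data. By (2), (4) and the Poincaré–Lelong formula,
$$h(\operatorname{div}\phi)=h'(\operatorname{div}\phi)=\int_{\mathcal Z(\mathbb C)}\log|\phi|\,\beta.\tag{5}$$

We claim that
$$h'(\mathcal Y)=\tfrac12h(\mathcal Y)\quad\text{if $\mathcal Y$ is vertical or is supported on $D$.}\tag{6}$$
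There are three cases.

*The cycle is vertical.* By (4) and admissibility, $\sum c_{\mathbf v}c_1(L_{v_1})\cdots c_1(L_{v_p})$ vanishes in the rational cohomology of the complex fibres. By smooth proper base change it vanishes in the $\ell$-adic cohomology of every geometric fibre. So $h(\mathcal Y)=h'(\mathcal Y)=0$.

*The cycle lies in a component $D_w$ disjoint from $D'$.* Disjointness on complex points implies disjointness over $\mathcal O$, since the strata are smooth over $\mathcal O$. On $D_w$, each $\bar L_{v_1}$ and $\bar L'_{v_1}$ is isometrically trivial, and $\gamma=\gamma'=0$. Again both heights vanish.

*The cycle lies in a component $D_w$ meeting $D'$.* Then $D_w$ is toric. By (T2) and (T3), there are isometries over $\mathcal O$
$$(\bar L'_v)^{\otimes2}|_{D_w}\cong\Phi^*(\bar L_v|_{D_w}).$$
Also $\gamma'=2^{-p}\Phi^*\gamma$ on $D_w$. The projection formula gives $h'(\mathcal Y)=2^{-p}h(\Phi_*\mathcal Y)$.

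The form $\beta$ vanishes on $D_w$. By (5) and the vertical case, $h$ restricted to $D_w$ factors through $\mathrm{CH}_{p-1}$ of the generic fibre. That group is generated by closures of torus orbits, on which $\Phi_*=2^{p-1}$. This proves (6).

**Step 5: conclusion.** Pull $\xi$ back to level $\ell$ and take closures in $\mathcal X$. Its divisor $\mathcal Y$ is a sum of vertical cycles and cycles supported on $D$. By (5), $h(\mathcal Y)=h'(\mathcal Y)$, and this value is a positive rational multiple of $\int_{U(\mathbb C)}\operatorname{reg}\xi\wedge\beta$. By (6) it equals half of itself, so it is zero in $\mathbb R/\mathbb Q\log\ell$. ∎

**Corollary 7.** *Let $\eta$ be a real $(p-1,p-1)$-form on $U(\mathbb C)$ with $dd^c\eta=0$, whose pullback to level 3 is a log form. Suppose that*
$$[d^c\eta]-[d^c\operatorname{reg}\xi]\in W_{2p-1}H^{2p-1}(U,\mathbb R)$$
*for some real combination $\xi$ of $K_1$-cycles. Then $\int\eta\wedge\beta=0$ for every admissible $\beta$.*

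*Proof.* Work at level 3. On the compactification, $-\operatorname{reg}\xi$ is a Green current for a cycle supported on $D$. Modulo the images of $\partial$ and $\bar\partial$, it equals a Green form with logarithmic singularities on an embedded resolution of that cycle [GS, Theorems 1.2.2 and 1.3.5].

So, after blowing up inside $D$, we may replace $\operatorname{reg}\xi$ by a real log form $\eta_\xi$. This changes neither $[d^c\operatorname{reg}\xi]$ nor the pairing with $\beta$. The form $\eta$ remains a log form on the blow-up [BKK].

By Lemma 3(a), $\eta-\eta_\xi$ is the $(p-1,p-1)$-component of a closed form. The form $\beta$ has type $(p,p)$ and is $d$ of a compactly supported form. Hence $\int(\eta-\eta_\xi)\wedge\beta=0$, and Theorem 6 finishes the proof. ∎

## 6. The Eisenstein form

### 6.1 A closed form at the cusp

Let $w=w(Y)$ be the point of the upper half plane for which $u=(w,1)^\top$ satisfies $u^\top Yu=0$. For $f\in S_k(\mathrm{SL}_2(\mathbb Z))$ with real Fourier coefficients, put
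$$\nu_j=u^\top(dr_j+X\,dt_j)\wedge\det(u,dt_j),$$
$$\Theta_f=f(w)\,dw\wedge(u^\top dX\,u)\wedge\nu_1\wedge\dots\wedge\nu_a,\qquad\theta_f=\operatorname{Re}\Theta_f.$$

**Lemma 8.** *The form $\theta_f$ descends to $U_P$. It is a closed $V$-valued $2$-form of total type $(p-1,p-1)$, and $\Phi^*\theta_f=2^{p-1}\theta_f$. If $f\neq0$, then $[\theta_f]\ne0$.*

*Proof.* *Values in $V$.* The two factors of $\nu_j$ span an isotropic plane, the same for each $j$. So $\bigwedge_j\nu_j\in V_{\mathbb C}$.

*Invariance.* The form $\Theta_f$ is invariant under translations in $r$ and $t$, and under the unipotent radical of $P(\mathbb R)$. It is homogeneous of degree $2a+2=k-2$ in $u$, so modularity of $f$ gives invariance under $\mathrm{SL}_2(\mathbb Z)$. The element $\mathrm{diag}(-1,1)$ sends $w$ to $-\bar w$ and $\Theta_f$ to $(-1)^{a+1}\overline{\Theta}_f=\overline{\Theta}_f$. Thus $\theta_f$ descends. The map $\Phi$ doubles $X$ and $r$ and fixes $w$ and $t$, which gives the factor $2^{a+1}$.

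*Closedness.* Put $b=u^\top Xu$. Then $dw\wedge u^\top dX\,u=dw\wedge db$, and
$$\nu_j=u^\top dr_j\wedge\det(u,dt_j)+b\,dt_j^1\wedge dt_j^2 .$$
All coefficients are holomorphic in $(w,b)$, so $d\Theta_f=0$.

*Type.* Differentiating $u^\top Yu=0$ shows that $dw$ is proportional to $u^\top dY\,u$. Hence $dw\wedge u^\top dX\,u$ is proportional to $(u^\top d\tau\,u)\wedge(u^\top d\bar\tau\,u)$.

Also, $u^\top Y$ is a nonzero multiple of $\det(u,\cdot)$. Hence $\nu_j$ is proportional to $u^\top(dr_j+\tau\,dt_j)\wedge u^\top(dr_j+\bar\tau\,dt_j)$. Since $dr_j+\tau\,dt_j=dz_j-d\tau\,t_j$, all of these 2-forms have type $(1,1)$.

*Nonvanishing.* A double cover of $U_P$ fibres over $\mathrm{SL}_2(\mathbb Z)\backslash\mathbb H$ by $w$. The fibre is $\mathbb R_{>0}\times\mathcal N$, where $\mathcal N$ is the compact nilmanifold with coordinates $(X,r,t)$.

For constant $u\in\mathbb C^2$, the forms $(u^\top dX\,u)\wedge\bigwedge_j\nu_j$ are closed. They define an equivariant map $\mathrm{Sym}^{k-2}\mathbb C^2\to H^{2a+1}(\mathcal N,\mathbb C)$. This map is nonzero: for $u=(1,0)^\top$ we get a volume form on the torus with coordinates $X_{11},r^1_j,t^2_j$.

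By Nomizu's theorem the target is an algebraic representation of $\mathrm{SL}_2$, so the map is a split injection. The class $[\theta_f]$ is the image of the real Eichler–Shimura class of $f$ under the resulting injection of $H^1(\mathrm{SL}_2(\mathbb Z),\mathrm{Sym}^{k-2}\mathbb C^2)$ into the cohomology of the total space. It is therefore nonzero. ∎

### 6.2 Induced representations

Let $G=\mathrm{Sp}_4(\mathbb R)$ and $K=\mathrm U(2)$, with Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$. For a $(\mathfrak g,K)$-module $I$, put
$$\mathcal C^q(I)=\mathrm{Hom}_K(\textstyle\bigwedge^q\mathfrak p,\,I\otimes V).$$
The Hodge decompositions of $\mathfrak p$ and $V$ make this a bicomplex, functorially in $I$. When $I$ consists of functions on $G$, its elements are $V$-valued forms, with their usual $\partial$ and $\bar\partial$ on the total space.

Let $f$ be a normalized eigenform of weight $k$. Let $\pi$ be the representation it generates in the cusp forms on $\mathrm{PGL}_2(\mathbb Z)\backslash\mathrm{PGL}_2(\mathbb R)$. Let $I(s)$ be the normalized induction of $\pi\otimes|\det|^s$ from $P$, realized as functions on $G$. Its infinitesimal character is $(s+\frac{k-1}2,\,s-\frac{k-1}2)$. For $s=\pm\frac12$ this is conjugate to $(a+2,a+1)$, the infinitesimal character of $V$.

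The map $\Phi$ is the composite of the Levi element $\sqrt2\cdot\mathrm{Id}\in\mathrm{GL}_2(\mathbb R)$ and the fibre dilation by $\sqrt2$. Therefore
$$\Phi^*=2^{s+3/2+a}\quad\text{on }\mathcal C^*(I(s)).\tag{7}$$

By the formula for $\Theta_f$, its coefficient functions on $\mathrm{SL}_2(\mathbb R)$ are multiples of the weight $k$ lift of $f$. Together with Lemma 8 and (7), this shows that $\theta_f\in\mathcal C^2(I(-\frac12))$.

Let $M_\infty(s):I(s)\to I(-s)$ be the standard archimedean intertwining operator. Since $\pi$ is tempered, it is holomorphic for $\operatorname{Re}s>0$. Its image at $s=\frac12$ is the Langlands quotient $J$ of $I(\frac12)$ [BW, IV.4].

**Lemma 9.** *The map $M_\infty(\frac12):\mathcal C^q(I(\frac12))\to\mathcal C^q(I(-\frac12))$ is bijective for $q\ne3$.*

*Proof.* The quotient $J$ occurs once in $I(\frac12)$. Every other constituent has Langlands exponent strictly smaller than $(\frac12,\frac12)$ [BW, IV.4.13].

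For the infinitesimal character $(a+2,a+1)$, the possible nonzero exponents are:

* $(\frac12,\frac12)$ and $(a+\frac32,a+\frac32)$, for the Siegel parabolic;
* $(a+1,0)$ and $(a+2,0)$, for the Klingen parabolic;
* $(a+2,a+1)$, for the Borel subgroup.

So every constituent $I'$ of the kernel is tempered. As $I'$ is unitary and has the infinitesimal character of $V$, the differential of $\mathcal C^*(I')$ is zero [BW, II.3.1]. As $I'$ is tempered and $\operatorname{rk}G=\operatorname{rk}K$, its cohomology is concentrated in the middle degree 3 [BW, III.5].

Thus $\mathcal C^q(I')=0$ for $q\ne3$, which gives injectivity. The source and target have the same finite dimension, because $I(\frac12)$ and $I(-\frac12)$ have the same $K$-types. ∎

### 6.3 The constant term

**Proposition 10.** *For each normalized eigenform $f$ of weight $k$, there is a real $V$-valued $2$-form $\eta_f$ on $\mathcal A_2$, of total type $(p-1,p-1)$, with the following properties.*

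1. *$dd^c\eta_f=0$, and the pullback of $\eta_f$ to level 3 is a log form.*
2. *For every test form,*
$$\int_{U(\mathbb C)}\eta_f\wedge\beta=\kappa_f\int_{U_P}\theta_f\wedge\beta_P,\qquad\kappa_f=\frac{L'(f,k/2)}{2\,\zeta(2)\,L(f,k/2+1)}.$$
3. *The class $e_f=[d^c\eta_f]$ lies in $W_{2p}H^3(\mathcal A_2,V_{\mathbb R})$.*

*Proof.* By Lemma 9 in degree 2, there is a unique $\varphi\in\mathcal C^2(I(\frac12))$ with $M_\infty(\frac12)\varphi=\theta_f$. By uniqueness, $\varphi$ is real and of type $(p-1,p-1)$. A closed form of pure type is killed by $\partial$ and $\bar\partial$, so $dd^c\theta_f=0$. Lemma 9 in degree 4 then gives $dd^c\varphi=0$.

Consider the level one Eisenstein series attached to $I(s)$. Its constant term along $P$ is given by the operator $1+c(s)M_\infty(s)$, where
$$c(s)=\frac{L(f,s+\frac{k-1}2)\,\zeta(2s)}{L(f,s+\frac{k+1}2)\,\zeta(2s+1)}$$
by Langlands' formula [La]; see also [H]. Its constant terms along the other standard proper parabolics vanish. It is holomorphic wherever its constant terms are [MW, IV.1].

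Since $k\equiv2\pmod4$, we have $L(f,k/2)=0$, and this zero cancels the pole of $\zeta(2s)$. The value $L(f,k/2+1)$ is nonzero, because its Euler product converges absolutely. Thus $c(s)$ is holomorphic at $\frac12$, with $c(\frac12)=\kappa_f$.

The Eisenstein series at $s=\frac12$ is therefore a $(\mathfrak g,K)$-map from $I(\frac12)$ to automorphic forms. Let $\eta_f$ be the image of $\varphi$. It is real, of type $(p-1,p-1)$ and $dd^c$-closed. Its average over translations in $x$ is its constant term,
$$\varphi+\kappa_f\theta_f.\tag{8}$$

*Proof of 1.* It remains to check growth. Up to the arithmetic group, a small punctured polydisc at a boundary point is covered by a region on which $x$ is bounded and $y=y_0+\sum s_iv_i$. Here $y_0$ lies in a compact subset of $C$, $s_i\ge0$, and the $v_i$ are rays of the fan.

On this region $Y^{-1}$ is bounded and $|y|=O(|\log|q_1\cdots q_r||)$. The constant forms in $(\tau,z)$ and their conjugates give a logarithmic frame. Automorphic forms have uniform moderate growth, and $r,t$ are polynomial in $x,y,Y^{-1}$. So all derivatives of all coefficients of $\eta_f$ are bounded by powers of $|y|$, as required.

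*Proof of 2.* Unfold the integral to $U_P$. Since $\beta_P$ is invariant under translation in $x$, we may replace $\eta_f$ by (8). It remains to show that $A=\int\varphi\wedge dd^c(\chi g)$ vanishes.

This number does not depend on $\chi$, because $dd^c\varphi=0$. By (7) and Lemma 4, $\Phi^*$ multiplies both $\varphi$ and $g$ by $2^p$. Hence
$$2^dA=\int\Phi^*\big(\varphi\wedge dd^c(\chi g)\big)=2^{2p}A .$$
Since $d=2p-1$, we get $A=0$.

*Proof of 3.* At level 3, the quotient $\mathrm{gr}^W_{2d}H^d$ is detected by integration over the compact $d$-tori around the zero-dimensional strata. Each of these is homologous to a torus $L_{\mathbb R}/L_3\times\{y\}$ at some cusp.

By (8), the integral of $d^c\eta_f$ over such a torus equals that of the closed form $d^c\varphi$. The map $\Phi$ multiplies this form by $2^p$ and the homology class of the torus by $2^d$, so the integral is zero. Thus $e_f\in W_{2d-1}$.

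By Lemma 3(a), $e_f\in F^p\cap\bar F^p$. This intersection is zero in a Hodge structure of types $(p-1,d)$ and $(d,p-1)$. Now (A2) gives $e_f\in W_{2p}$. ∎

Let $\mathcal S$ be the real span of the normalized eigenforms of weight $k$ with $L'(f,k/2)\neq0$. It has dimension $r_k$. Extend $f\mapsto\eta_f$ and $f\mapsto e_f$ linearly to $\mathcal S$.

**Corollary 11.** *If $0\neq f\in\mathcal S$, there is no real combination $\xi$ of $K_1$-cycles on $U$ with $e_f-[d^c\operatorname{reg}\xi]\in W_{2p-1}$.*

*Proof.* Write $f=\sum b_if_i$ in terms of eigenforms. Then $\tilde f=\sum b_i\kappa_{f_i}f_i$ is nonzero. By Lemmas 5 and 8 and Proposition 10, some admissible test form satisfies
$$\int\eta_f\wedge\beta=\int\theta_{\tilde f}\wedge\beta_P\ne0.$$
Now apply Corollary 7. ∎

## 7. Proofs of the main theorems

Write $\overline{\mathcal M}=\overline{\mathcal M}_{2,n}$ and $\mathcal M^{ct}=\overline{\mathcal M}\setminus\Delta_0$. Both have dimension $d$. The Abel–Jacobi sections $\mathcal O(x_j-x_{a+j})$ extend over curves of compact type. They define a proper, surjective, generically finite morphism over $\mathcal A_2$,
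$$\mu:\mathcal M^{ct}\to U.$$

We use real coefficients. There is an exact sequence
$$H^{2p-1}(\overline{\mathcal M})\to H^{2p-1}(\mathcal M^{ct})\xrightarrow{\ \delta\ }H_{2p-2}(\Delta_0)\to H^{2p}(\overline{\mathcal M}).\tag{9}$$
We give the third term the weights of $H^{2p}_{\Delta_0}(\overline{\mathcal M})$. By Deligne [D], $\ker\delta=W_{2p-1}$, and the subspace $W_{2p}$ of the third term is the image of $H_{2p-2}(\overline{\mathcal M}_{1,n+2})$.

Let $\mathcal R\subset H_{2p-2}(\Delta_0)$ consist of the classes of real cycles on $\Delta_0$, defined over $\mathbb Q$, that are rationally equivalent to zero on $\overline{\mathcal M}$. It is an $\mathfrak S_n$-subrepresentation.

**Lemma 12.** *If $0\neq f\in\mathcal S$, then $\delta\mu^*e_f\notin\mathcal R$.*

*Proof.* Suppose otherwise. Then $\delta\mu^*e_f$ is the class of a cycle $\sum m_i\operatorname{div}\phi_i$ supported on $\Delta_0$. The restriction $\xi$ of $\sum m_i(Z_i,\phi_i)$ to $\mathcal M^{ct}$ is a real combination of $K_1$-cycles.

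By Poincaré–Lelong, after changing the sign of $\xi$ if necessary, $\delta[d^c\operatorname{reg}\xi]=\delta\mu^*e_f$. Hence $\mu^*e_f-[d^c\operatorname{reg}\xi]\in W_{2p-1}$.

Proper pushforward of $K_1$-cycles, defined by norms, commutes with $\operatorname{reg}$. The Gysin map $\mu_*$ preserves weights. So
$$(\deg\mu)\,e_f-[d^c\operatorname{reg}\mu_*\xi]\in W_{2p-1},$$
contradicting Corollary 11. ∎

In the spectral sequence (A4), direct images of odd degree have no cohomology, because the hyperelliptic involution acts on them by $-1$. The sheaves $B^q$ have no cohomology above degree 2. Together with (A1), this shows that the deepest step of the Leray filtration on $H^{2a+3}(\mathcal M^{ct})$ is $H^3(\mathcal A_2,A^{2a})$. It contains
$$H^3(\mathcal A_2,V)\otimes\mathsf S,\qquad\mathsf S=\mathrm{Hom}(V,A^{2a}).$$

The fibre of $\mathcal M^{ct}$ over a smooth curve $C'$ is its Fulton–MacPherson space of $2a$ points. In the cohomology of this space, $V$ occurs only in $H^1(C')^{\otimes2a}$, since every other summand has fewer than $2a$ factors $H^1(C')$. By Schur–Weyl duality and the Koszul sign rule, $\mathsf S$ is the irreducible representation $(a,a)\otimes\mathrm{sgn}=(2^a)$. By functoriality, $\mu^*e_f=e_f\otimes s_0$ for a fixed $s_0\in\mathsf S$.

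**Proposition 13.** *The map $\mathcal S\otimes\mathsf S\to H_{2p-2}(\Delta_0)/\mathcal R$ given by $f\otimes s\mapsto\delta(e_f\otimes s)$ is injective.*

*Proof.* The kernel is a subrepresentation and $\mathsf S$ is absolutely irreducible. So the kernel is $\mathcal S_0\otimes\mathsf S$ for a subspace $\mathcal S_0\subset\mathcal S$. Taking $s=s_0$ and applying Lemma 12 gives $\mathcal S_0=0$. ∎

Let $\mathcal H\subset H_{2p-2}(\Delta_0)$ be the span of the classes $\delta(e_f\otimes s)$. By Proposition 13, $\mathcal H\cong\mathsf S^{\oplus r_k}$ and $\mathcal H\cap\mathcal R=0$. By Proposition 10 and (9), $\mathcal H$ lies in $W_{2p}$ and maps to zero in $H^{2p}(\overline{\mathcal M})$.

### Proof of Theorem 2

All even cohomology of $\overline{\mathcal M}_{1,n+2}$ is tautological [P1]. So every element of $\mathcal H$ comes from $R^{p-1}(\overline{\mathcal M}_{1,n+2})_{\mathbb R}$. Let $\widetilde{\mathcal H}$ be the preimage of $\mathcal H$ in that group, and let $\mathcal K\subset R^p(\overline{\mathcal M})_{\mathbb R}$ be its pushforward. The classes in $\mathcal K$ are homologically trivial.

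If an element of $\widetilde{\mathcal H}$ pushes forward to zero in Chow, then its homology class lies in $\mathcal H\cap\mathcal R=0$. So $\mathcal K$ surjects equivariantly onto $\mathcal H$. Thus $(2^a)$ occurs at least $r_k$ times in the kernel of (1), over $\mathbb R$ and hence over $\mathbb Q$.

It remains to show that $r_k\ge1$. For $k\equiv2\pmod4$, the completed $L$-function of any cusp form $f$ has central derivative
$$2\int_1^\infty f(iy)\,y^{k/2}\log y\,\frac{dy}y .$$
Take $f=\Delta E_6E_4^{(k-18)/4}$. The functions $\Delta(iy)$ and $E_4(iy)$ are positive. The function $E_6(iy)$ is strictly increasing and vanishes at $y=1$. So the integral is positive, and by linearity it is nonzero for some eigenform. ∎

### Proof of Theorem 1

Take $a=7$, so that $p=9$ and $r_{18}=1$. We compute $\mathrm{gr}^W_{18}H^{17}(\mathcal M^{ct})$. By (A1) and (A4), only $H^1(B^{16})$ and $H^3(A^{14})$ can contribute.

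The pullback of $B^{16}$ to $\mathcal M_{1,1}^2$ is a sum of twists of systems $V_i\boxtimes V_j$. Such a system has nonzero $H^1$ only if exactly one index, say $i$, is positive. Its $H^1$ then has weights $i+1$ and $2i+2$, never $i+2$. So $H^1(B^{16})$ has no part of weight 18.

The system $A^{14}$ involves only $V_{l,m}$ with $l+m\le14$. By (A3), its contributions come from eigenforms of weight at most 18 with vanishing central value. The forms $\Delta$ and $\Delta E_4$ are positive on the imaginary axis, so their central values are nonzero. Only the form of weight 18 remains, with $(l,m)=(7,7)$. Therefore
$$\mathrm{gr}^W_{18}H^{17}(\mathcal M^{ct})\cong\mathsf S .$$

By (9) and strictness for weights, $\delta$ identifies this space with the kernel of $W_{18}H_{16}(\Delta_0)\to H^{18}(\overline{\mathcal M})$. That kernel contains $\mathcal H\cong\mathsf S$, so it equals $\mathcal H$.

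By (Q1), the class of $\mathsf Q$ in $H_{16}(\Delta_0)$ is a nonzero element of this kernel. Since $\mathcal H\cap\mathcal R=0$, the cycle $\mathsf Q$ is not rationally equivalent to zero. The statement for $g+n\ge16$ now follows from (Q2). ∎
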